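\documentclass[reqno,letterpaper]{amsart}
\usepackage{amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\dg}{\mathrm{deg}}
\newcommand{\te}{\tilde e}
\newcommand{\tl}{\tilde l}

\title[Maxwell and Fackerell--Ipser equations on Kerr]
{Energy and Morawetz estimates for the Maxwell and Fackerell--Ipser equations on all subextremal Kerr spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the energy of a Maxwell field outside any subextremal Kerr black hole is bounded for all time by a constant times its initial energy, and that the field minus its Coulomb part satisfies a Morawetz estimate. The only norm of the data that enters is the $L^2$ norm of the field. The main step is the corresponding theorem for arbitrary solutions of the Fackerell--Ipser equation, a wave equation with trapping, superradiance and a complex potential that is not small.
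\end{abstract}

\maketitle

\section{Introduction}

Let $(\cM,g)$ be the exterior of a Kerr black hole with parameters $|a|<M$, together with its future event horizon. We study the Maxwell system
\begin{equation}\label{eq:Maxwell}
dF=0,\qquad d{\star}F=0,
\end{equation}
and the Fackerell--Ipser equation
\begin{equation}\label{eq:FI}
Pu:=(\Box_g+V)u=0,\qquad V=\frac{2M}{p^3},\qquad p=r-ia\cos\theta .
\end{equation}
Here $\cM=\R_t\times[r_+,\infty)\times S^2$, the signature is $-+++$, and $r_+$ is the larger root of $\Delta=r^2-2Mr+a^2$. The level sets $\Sigma_t$ of $t$ are spacelike, cross the horizon, and agree with Boyer--Lindquist slices for large $r$. The stationary solutions that appear below are the Coulomb fields $F_q$ and the functions $q/p$, where $q\in\mathbb{C}$ combines the electric and magnetic charges.

We write $\partial$ for the frame $(\partial_t,\partial_r,r^{-1}\partial_\theta,(r\sin\theta)^{-1}\partial_\varphi)$, and $|F|^2$ for the sum of the squares of the components in this frame. Integrals over $\Sigma_t$ use the measure $r^2dr\,d\sigma$, where $d\sigma$ is the area element of $S^2$, and spacetime integrals use $dt\,r^2dr\,d\sigma$. The energies are
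\[
E_{\mathrm{em}}(t)=\int_{\Sigma_t}|F|^2,\qquad
\cE[u](t)=\int_{\Sigma_t}|Du|^2,\quad\text{where } Du=p^{-1}\partial(pu).
\]
Fix $\delta\in(0,1)$ and a smooth function $\chi(t)$ that equals $0$ for $t\le2$ and $1$ for $t\ge3$. Let $\Gamma=(1-\partial_t^2-\partial_\varphi^2)^{-1/8}$, acting on components. In both theorems, $I_*\subset(r_+,\infty)$ is a compact interval containing the radii of the trapped null geodesics, and neither $I_*$ nor $C$ depends on the solution.

\begin{theorem}\label{thm:Maxwell}
Let $|a|<M$. If $F$ is a smooth solution of \eqref{eq:Maxwell} whose data agree with those of $F_q$ outside a compact set, then
\begin{subequations}
\begin{gather}
\forall t\ge0:\qquad E_{\mathrm{em}}(t)\le CE_{\mathrm{em}}(0),\label{eq:MaxEnergy}\\
\int_{t\ge0,\ r\notin I_*}\frac{|F-F_q|^2}{r^{1+\delta}}\le CE_{\mathrm{em}}(0),\label{eq:MaxMor}\\
\int_{\cM}\frac{|\Gamma(\chi(F-F_q))|^2}{r^{1+\delta}}\le CE_{\mathrm{em}}(0).\label{eq:MaxRef}
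\end{gather}
\end{subequations}
\end{theorem}

\begin{theorem}\label{thm:FI}
Let $|a|<M$. If $u$ is a smooth solution of \eqref{eq:FI} whose data agree with those of some $q/p$ outside a compact set, then
\begin{subequations}
\begin{gather}
\forall t\ge0:\qquad \cE[u](t)\le C\cE[u](0),\label{eq:FIEnergy}\\
\int_{t\ge0,\ r\notin I_*}\frac{|Du|^2}{r^{1+\delta}}\le C\cE[u](0),\label{eq:FIMor}\\
\int_{\cM}\frac{|\Gamma(\chi Du)|^2}{r^{1+\delta}}\le C\cE[u](0).\label{eq:FIRef}
\end{gather}
\end{subequations}
\end{theorem}

Since $C$ does not depend on the size of the compact set, the estimates extend by density to data of finite energy. In the refined estimates \eqref{eq:MaxRef} and \eqref{eq:FIRef}, the trapped region is included at the cost of a quarter of a derivative.

Neither energy bound follows from a conservation law. For the Maxwell field, the energy associated with $\partial_t$ is conserved, but it is indefinite in the ergoregion. For \eqref{eq:FI} there is the further problem that $V$ is complex. Moreover, when $|a|$ is comparable to $M$, neither the rotation nor $\Im V$ can be treated as a small perturbation.

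Equation \eqref{eq:FI} is satisfied by a multiple of the middle component of a Maxwell field \cite{FI}. It is the case $s=1$ of the family $(\Box_g+2s^2Mp^{-3})u=0$ from \cite{AA}. Andersson, Blue and Nicolas \cite{ABN} introduced a model for this family, with a small complex potential and no ergoregion. They observed that a Morawetz estimate refined at the trapped set is what closes the energy estimate. Theorem \ref{thm:FI} is the result that their model was designed to lead to when $s=1$.

On the Schwarzschild spacetime, decay of Maxwell fields was proved in \cite{Blue,Pasq}. Sterbenz and Tataru \cite{StT} proved local energy decay at the level of the $L^2$ norm on spherically symmetric black holes, and estimates of this kind are the hypothesis of the pointwise theory in \cite{MTT}. For $|a|\ll M$, Andersson and Blue \cite{AB} bounded the sum of the Maxwell energy and an energy of the middle component, which contains one more derivative. Their use of \eqref{eq:FI} is restricted to solutions that come from Maxwell fields. See also \cite{Ma,GMFA} for slow rotation.

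For the full range $|a|<M$, the case $s=0$ is due to Dafermos, Rodnianski and Shlapentokh-Rothman \cite{DRS}. Boundedness and decay for the Teukolsky equations \cite{Teu}, which govern the extreme components, were proved by Shlapentokh-Rothman and Teixeira da Costa \cite{ST}; see also \cite{Millet}. Benomio and Teixeira da Costa \cite{BT} deduced boundedness and decay of the middle components. The nonlinear stability of subextremal Kerr is the subject of \cite{Hintz,Szeftel}. Thus it is already known that sufficiently regular and localised Maxwell fields decay. In \cite{ST,BT}, however, the norms of the data involve derivatives of the field and growing weights in $r$. The new content of Theorem \ref{thm:Maxwell} is that the physical energy alone controls the evolution.

Theorem \ref{thm:FI} is not a consequence of results on Maxwell fields, because \eqref{eq:FI} has solutions that are not middle components (Remark \ref{rem:exact}). We know of no earlier proof of decay, or of mode stability, for general solutions of \eqref{eq:FI} on rapidly rotating black holes. A numerical study is in \cite{RT}.

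The proofs quote the estimates for $\Box_g$ from \cite{DRS,DHRT1} and the mode stability of the Teukolsky equation \cite{Whiting,SR,AMPW,CT}. A version of the rescaled multiplier of \cite{ABN} shows that the resolvent of $\Box_g$ gains half a derivative, which makes $V$ negligible at high frequency. At bounded frequency we use a compactness argument, in the spirit of \cite{MST}. It requires mode stability for \eqref{eq:FI}, which we obtain by using the solution as a Debye potential, a construction that goes back to Cohen and Kegeles \cite{CK} and Wald \cite{Wald}. To reach the $L^2$ level for the Maxwell field, we commute with a function of the Carter operator of order $-1$ that is local in time. The final step splits the field into finitely many frequency cones, as is done for scalar waves in \cite{DRS,DHRT2}.

Throughout, $A\lesssim B$ means $A\le CB$ with a constant independent of the solution, the time and the frequency. The $L^2$ norm on a slice is $\|\cdot\|$, unless we say otherwise.

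\section{Preliminary energy estimates}

\subsection{The equations in the principal frame}
Let $(v,r,\theta,\varphi)$ be ingoing Kerr coordinates. Then $t=v-h(r)$, where $h=r_*$ for large $r$ and $dr_*/dr=(r^2+a^2)/\Delta$. In these coordinates, set $\rho=|p|$ and
\begin{gather*}
\cT=(r^2+a^2)\partial_v+a\partial_\varphi,\qquad Z=a\sin\theta\,\partial_v+\frac1{\sin\theta}\partial_\varphi,\\
n=\partial_r,\qquad l=\Delta\partial_r+2\cT,\qquad e_\pm=\partial_\theta\pm iZ,\qquad \tl=l+\Delta',\qquad\te_\pm=e_\pm+\cot\theta .
\end{gather*}
With a dot for the symmetric product, $\rho^2g^{-1}=n\cdot l+e_+\cdot e_-$. The null vectors $l$ and $-n$ are future directed, and the frame $(n,r^{-2}l,r^{-1}e_\pm)$ is uniformly equivalent to $\partial$. Both $n$ and $l$ commute with $e_\pm$, and
\begin{equation}\label{eq:comm}
\begin{gathered}
[n,l]=\Delta'n+4r\partial_v,\qquad [e_+,e_-]=\cot\theta\,(e_+-e_-)-4ia\cos\theta\,\partial_v,\\
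\rho^2\partial_v=\cT-a\sin\theta\,Z .
\end{gathered}
\end{equation}
The wave operator is
\begin{equation}\label{eq:box}
\rho^2\Box_g=\partial_r\Delta\partial_r+2\cT\partial_r+2r\partial_v-\Lambda,\qquad
\Lambda=-\frac1{\sin\theta}\partial_\theta\sin\theta\,\partial_\theta-Z^2 .
\end{equation}
The operator $\Lambda$ is the Carter operator, and it commutes with $\rho^2\Box_g$.

We always write $w=pu$. Then
\begin{equation}\label{eq:factor}
\begin{aligned}
\rho^2p^{-1}Pu=\rho^2\nabla^\mu(p^{-2}\nabla_\mu w)
&=n(p^{-2}lw)+\te_-(p^{-2}e_+w)\\
&=\tl(p^{-2}nw)+\te_+(p^{-2}e_-w).
\end{aligned}
\end{equation}
The first equality follows from $\Box_gp^{-1}=-2Mp^{-4}$. The two factorised expressions differ from the divergence by $\pm$ the vector field
\[
\partial_r(p^{-2}\cT)+\frac{i}{\sin\theta}\partial_\theta(p^{-2}\sin\theta\,Z)
=2\bar pp^{-2}\partial_v-2p^{-3}(\cT-a\sin\theta\,Z)=0
\]
applied to $w$, where the derivatives on the left act on the coefficients.

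We call a complex two-form self-dual if $\cF(n,e_+)=\cF(l,e_-)=0$ and $\cF(n,l)=\cF(e_-,e_+)$. With a suitable orientation, \eqref{eq:Maxwell} says that the self-dual form $\cF=F+i{\star}F$ is closed. Its components are
\[
\alpha=\rho^{-2}\cF(l,e_+),\qquad \phi=\rho^{-2}\cF(n,l),\qquad \beta=\rho^{-2}\cF(e_-,n),
\]
and $|\cF|^2\approx r^{-2}|\alpha|^2+|\phi|^2+r^2|\beta|^2$. Put $u=p\phi$, so that $w=p^2\phi$. Evaluating $d\cF$ on the frame with \eqref{eq:comm} gives the Newman--Penrose equations
\begin{equation}\label{eq:NP}
n\alpha=-p^{-2}e_+w,\quad \te_-\alpha=p^{-2}lw,\qquad \tl\beta=-p^{-2}e_-w,\quad \te_+\beta=p^{-2}nw .
\end{equation}
By \eqref{eq:factor}, they imply $Pu=0$. The Coulomb field has $\alpha=\beta=0$ and $w=q$. The flux of a closed form $\cF$ through a sphere of constant $t$ and $r$ is a multiple of the conserved charge
\begin{equation}\label{eq:Gauss}
q=\frac1{4\pi}\int_{S^2}\Big((r^2+a^2)p^{-2}w+\frac i2a\sin\theta\,(\alpha+\Delta\beta)\Big)d\sigma .
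\end{equation}
The normalisation comes from
\begin{equation}\label{eq:mean}
\int_{S^2}(r^2+a^2)p^{-2}d\sigma=4\pi .
\end{equation}

\subsection{The energy of the Fackerell--Ipser equation}
On each slice, define
\[
\|u\|_\cX^2=\int_{\Sigma_t}\frac{|\partial u|^2+r^{-2}|u|^2}{r^{1+\delta}},\qquad
[u]^2=\int_{\Sigma_t}\frac{|Du|^2}{r^{1+\delta}},\qquad \|f\|_\cY=\|rf\| ,
\]
and $E[u]=\|\partial u\|^2+\|r^{-1}u\|^2$. Let $\ell(w)$ be the integral of $w$ over the shell $\{r\le r_++1\}$ against a fixed bounded weight, with $\ell(1)=1$. The Poincar\'e inequality on the shell and the Hardy inequality in $r$ give
\begin{equation}\label{eq:Hardy}
\|u\|_\cX\lesssim[u]+|\ell(pu)|,\qquad E[u]\lesssim\cE[u]+|\ell(pu)|^2 .
\end{equation}

If $Pu=f$, then \eqref{eq:factor} gives
\[
\nabla^\mu(\rho^{-2}\nabla_\mu w)=\rho^{-2}\big(pf+2i\nabla^\mu(\arg p)\nabla_\mu w\big),\qquad |\partial\arg p|\lesssim r^{-2}.
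\]
Multiply by $X\bar w$, where $X$ is a stationary, future timelike vector field equal to $\partial_t$ for large $r$, and integrate the real part by parts. The flux through the horizon has a favourable sign. The terms from the deformation of $X$ and from $X\rho$ are supported in a bounded range of $r$. Hence
\begin{equation}\label{eq:FIprelim}
\cE[u](t)\lesssim\cE[u](0)+\int_0^t\big([u]^2+\|f\|_\cY^2\big)dt' .
\end{equation}
We cannot apply this directly to a solution of \eqref{eq:FI}, since $[u]$ does not degenerate at the trapped set.

\subsection{The energy of the Maxwell field}
The next estimate reduces the Maxwell system to its middle component. It allows the middle component to be uncontrolled on one short interval of radii. Let $I_*\subset(r_+,\infty)$ be any fixed compact interval.

\begin{lemma}\label{lem:transport}
There is $\epsilon>0$ such that the following holds for every $I=[s_1,s_2]\subset I_*$ with $0\le s_2-s_1\le\epsilon$. If $\cF$ is smooth and self-dual, with compact support on bounded time intervals, then on any slab $t_0\le t\le t_1$,
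\[
\sup_t\|\cF\|^2+\int_{r\notin I}\frac{|\cF|^2}{r^{1+\delta}}\lesssim\|\cF(t_0)\|^2+\int_{r\notin I}\frac{|\phi|^2}{r^{1+\delta}}+\Big(\int\|d\cF\|\,dt\Big)^2 .
\]
\end{lemma}

\begin{proof}
The tensor $T_{\mu\nu}=2\cF_{\mu\gamma}\bar\cF_\nu{}^\gamma$ is a positive multiple of the Maxwell stress tensor. It is trace-free, its divergence is $O(|\cF||d\cF|)$, and
\begin{gather*}
T(l,l)=\rho^2|\alpha|^2,\qquad T(n,n)=\rho^2|\beta|^2,\qquad T(n,l)=-\rho^2|\phi|^2,\\
|T(l,Z)|\lesssim\rho^2|\alpha||\phi|,\qquad |T(n,Z)|\lesssim\rho^2|\beta||\phi| .
\end{gather*}
Let $X=g_1l-g_2n+\gamma\partial_\varphi$, with coefficients that are Lipschitz functions of $r$. Because $T$ is trace-free, the bulk term $\mathcal K=T^{\mu\nu}\nabla_\mu X_\nu$ satisfies
\[
2\rho^2\mathcal K=-T\big(\mathcal L_X(\rho^2g^{-1})\big)=T\big([n,l],g_1l+g_2n\big)+T\big(l+\Delta n,\ g_1'l-g_2'n+\gamma'\partial_\varphi\big).
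\]
With $W=\Delta'\rho^2-2r\Delta=O(r^2)$, the identities \eqref{eq:comm} turn this into
\begin{align*}
2\rho^2\mathcal K={}&(\rho^2g_1'+2rg_1)|\alpha|^2+(Wg_2-\rho^2\Delta g_2')|\beta|^2\\
&+\big(\rho^2(g_2'-\Delta g_1')-Wg_1-2rg_2\big)|\phi|^2\\
&+O\big(r(g_1|\alpha|+g_2|\beta|)|\phi|\big)+\gamma'\,T(l+\Delta n,\partial_\varphi).
\end{align*}
Let $\eta=0$ on $I$ and $\eta'=C_0r^{-1-\delta}$ off $I$, with $C_0$ large, and take
\[
g_1=\frac{e^{\eta}}{r^2+a^2},\qquad g_2=\frac{e^{-\eta}\Delta(\max(r,s_1))}{r^2+a^2}.
\]
On $I$ take $\gamma=2a/(s_1^2+a^2)-2a/(r^2+a^2)$. Extend $\gamma$ continuously, so that it is linear on $[s_2,2s_2-s_1]$ and vanishes outside $[s_1,2s_2-s_1]$. Then $|\gamma|\lesssim\epsilon$ and $|\gamma'|\lesssim1$. On $I$, the field $X=2\partial_v+2a(s_1^2+a^2)^{-1}\partial_\varphi$ is Killing, so $\mathcal K=0$ there.

Off $I$, the coefficient of $|\alpha|^2$ is at least $\rho^2\eta'g_1$. The coefficient of $|\beta|^2$ is
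\[
g_2\Big(\rho^2\Delta\eta'-\frac{2ra^2\sin^2\theta\,\Delta}{r^2+a^2}+1_{r<s_1}\Delta'\rho^2\Big)\ge g_2\big(\tfrac12\rho^2\Delta\eta'+1_{r<s_1}\Delta'\rho^2\big),
\]
which is positive up to and including the horizon. The coefficient of $|\phi|^2$ is $2r(e^\eta-e^{-\eta})+O(r^{1-\delta})$, and $\eta>0$ for $r>s_2$.

Fix $C_0$ large and then $\epsilon$ small compared with $1/C_0$. Then $e^{\pm\eta}\approx1$ on the support of $\gamma$, so the $\gamma'$ term is absorbed up to a multiple of $|\phi|^2$. The cross terms are treated by the Cauchy--Schwarz inequality. We obtain
\[
\mathcal K\ge r^{-1-\delta}\big(c|\cF|^2-C|\phi|^2\big)\qquad\text{for } r\notin I .
\]
For small $\epsilon$, the field $X$ is uniformly future timelike. Its energy on $\Sigma_t$ is therefore comparable to $\|\cF\|^2$, and its flux through the horizon is non-negative. The divergence theorem finishes the proof.
\end{proof}

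\section{The Morawetz estimate for the wave operator}

\subsection{The estimates that we quote}
There is a compact interval $I_0\subset(r_+,\infty)$, containing the trapped radii, with the following properties. Let $\|\cdot\|_\dg$ be the norm $\|\cdot\|_\cX$ with the term $|\partial u|^2$ omitted for $r\in I_0$. By \cite[Theorem 3.1]{DRS}, solutions of $\Box_g\psi=0$ with $E[\psi](0)<\infty$ satisfy
\begin{equation}\label{eq:DRS}
\sup_{t\ge0}E[\psi](t)+\int_0^\infty\|\psi\|_\dg^2dt\lesssim E[\psi](0).
\end{equation}
If the data are smooth and compactly supported, then $\int_0^\infty\|\psi\|_\cX^2dt$ is finite, by the higher order estimates in \cite[Theorem 3.2]{DRS}. We also use the inhomogeneous version of \eqref{eq:DRS}, which is recorded in \cite[\S1.1.2]{DHRT1} and derived in that paper from \cite{DRS}. For $H\in C_c^\infty(\cM)$, the retarded solution of $\Box_g\psi=H$ satisfies
\begin{equation}\label{eq:DHRT}
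\int_\R\|\psi\|_\dg^2dt\lesssim\int_\cM\big(|\partial\psi|+r^{-1}|\psi|+|H|\big)|H| .
\end{equation}
We fix compact intervals $I_0\subset I_1\subset I_*\subset(r_+,\infty)$, each in the interior of the next.

A function has \emph{frequency} $(\omega,m)$ if $\partial_tu=-i\omega u$ and $\partial_\varphi u=imu$. Its norms are evaluated on $\Sigma_0$, with $\partial_t=-i\omega$ included in $\partial$ and $D$. The Fourier--Laplace transform $\hat u(\omega,m)=\int e^{i\omega t}u_m\,dt$ of the $m$th azimuthal component of $u$ is regarded as a function of this frequency. Put
\[
K=\omega(r^2+a^2)-am,\qquad \lambda=1+|\omega|+|m|,\qquad \mu=1+|\omega|+|am| .
\]
At frequency $(\omega,m)$,
\begin{equation}\label{eq:V}
\|Vu\|_\cY\lesssim\|r^{-(3+\delta)/2}u\|\lesssim\lambda^{-1}\|u\|_\cX ,
\end{equation}
and $V:\cX\to\cY$ is compact because $\delta<1$. Also, $\|u\|_\cX\lesssim[u]$ whenever $(\omega,m)$ is bounded away from $(0,0)$.

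\subsection{A refinement at the trapped set}
Let $\omega$ be real and $(\omega,am)\ne0$. Put $\Pi=K/\sqrt\Delta$ and $Q=\Pi^2$. Then
\begin{gather*}
\Pi'=\Delta^{-3/2}(r-M)(am-\omega\xi),\qquad \xi=r^2+a^2-\frac{2r\Delta}{r-M},\\
\xi'=-2(r-M)-\frac{2M(M^2-a^2)}{(r-M)^2}<0 .
\end{gather*}
Where $\Pi=0$, we have $\omega\ne0$ and $\Pi'=2\omega r/\sqrt\Delta\ne0$. Where $\Pi'=0$, we have $\omega\ne0$ and $\Pi\Pi''=-2\omega^2r\xi'/\Delta>0$. Thus every critical point of $Q$ in $(r_+,\infty)$ is a non-degenerate minimum.

It follows that $Q$ has a unique minimum point $r_0$ on $I_1$, possibly an endpoint. This point is a continuous function of the direction of $(\omega,am)$. By compactness, there is $c>0$ such that, for unit vectors $(\omega,am)$, $|Q'|\le c$ implies $Q''\ge c$ on $I_1$. Therefore
\begin{equation}\label{eq:Q}
(r-r_0)Q'\gtrsim(\omega^2+a^2m^2)(r-r_0)^2\qquad\text{on }I_1 .
\end{equation}
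When $(\omega,am)=0$, choose $r_0\in I_1$ arbitrarily. Define
\[
\zeta=\min\big(1,\ |r-r_0|+\mu^{-1/2}\big),\qquad\text{so that }\zeta\gtrsim\lambda^{-1/2}.
\]

\begin{lemma}\label{lem:local}
If $u$ has real frequency $(\omega,m)$, then, with integrals over $\Sigma_0$,
\[
\int_{r\in I_0}\zeta|\partial u|^2\lesssim\int_{r\in I_1\setminus I_0}|\partial u|^2+\int_{r\in I_1}\big(|u|^2+|\Box_gu|^2\big).
\]
\end{lemma}

\begin{proof}
Let $\kappa(r)$ equal $1$ on $I_0$ and be supported in the interior of $I_1$. Let $dx=dr/\sqrt\Delta$, and let $x_0$ correspond to $r_0$. Restrict $u$ to $v=0$ and put $U=\kappa\Delta^{1/4}e^{-i\int K/\Delta\,dr}u$. By \eqref{eq:box},
\[
U_{xx}+(Q-\Lambda)U=H,
\]
where $\int\|H\|^2dx$ is bounded by the right-hand side of the lemma. In this proof, norms and inner products are those of $L^2(S^2)$. The operator $\Lambda$ is non-negative and independent of $x$. Pairing with $2fU_x+f_xU$, for a real function $f$, gives
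\begin{equation}\label{eq:mult}
\int\Big(2f_x\|U_x\|^2+\big(fQ_x-\tfrac12f_{xxx}\big)\|U\|^2\Big)dx=-\Re\int\langle H,2fU_x+f_xU\rangle dx .
\end{equation}
Suppose that $\mu\ge2$. Take $f=x-x_0+\arctan y$, where $y=(x-x_0)/\varrho$ and $\varrho=C_0\mu^{-1/2}$. By \eqref{eq:Q}, if $C_0$ is large,
\[
fQ_x-\tfrac12f_{xxx}\ge\varrho^{-3}\Big(cC_0^4\,y\arctan y+\frac{1-3y^2}{(1+y^2)^3}\Big)\gtrsim\varrho^{-3}(1+|y|)\gtrsim\mu^2\zeta .
\]
Since $|f|\lesssim1$ and $1\le f_x\lesssim\mu^{1/2}$, the right-hand side of \eqref{eq:mult} can be absorbed, leaving
\[
\int\big(\|U_x\|^2+\mu^2\zeta\|U\|^2\big)dx\lesssim\int\|H\|^2dx .
\]
For $\mu\le2$, the term $\mu^2\zeta\|U\|^2$ is bounded directly by the right-hand side of the lemma.

In either case, pair the equation with $\zeta_1U$, where $\zeta_1=((x-x_0)^2+\varrho^2)^{1/2}\approx\zeta$:
\[
\int\zeta_1\big(\|U_x\|^2+\langle\Lambda U,U\rangle\big)dx=\int\Big(\big(\zeta_1Q+\tfrac12\partial_x^2\zeta_1\big)\|U\|^2-\zeta_1\Re\langle H,U\rangle\Big)dx .
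\]
The right-hand side is controlled, because $Q\lesssim\mu^2$ and $\partial_x^2\zeta_1\le\varrho^{-1}$. On $I_0$, we have $\|\partial u\|^2\lesssim\|U_x\|^2+\mu^2\|U\|^2+\langle\Lambda U,U\rangle$, so the lemma follows.
\end{proof}

\subsection{The resolvent of the wave operator}
Let $f\in C_c^\infty(\Sigma_0)$ have azimuthal number $m$. Let $\psi_f$ be the retarded solution whose source is $f$ times the Dirac mass at $t=0$. Define $G_0(\omega)f=\hat\psi_f(\omega)$, so that $\Box_gG_0f=f$ at frequency $(\omega,m)$.

\begin{lemma}\label{lem:G0}
For $\Im\omega>0$, the map $G_0(\omega)$ extends to a holomorphic family of operators $\cY\to\cX$, and
\begin{equation}\label{eq:G0}
\|G_0f\|_\cX\lesssim\lambda^{1/2}\|f\|_\cY .
\end{equation}
In addition, uniformly on bounded sets of frequencies,
\begin{equation}\label{eq:rad}
\|r^{-3}l(pG_0f)\|\lesssim\|f\|_\cY .
\end{equation}
\end{lemma}

\begin{proof}
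By density, we may take $f\in C_c^\infty$. Then $\psi_f\in L^2_t\cX$, so $G_0f$ and $\partial G_0f$ lie in Hardy spaces $H^2$ of the upper half-plane.

Apply \eqref{eq:DHRT} to the source $k(t)f$, for which the solution is $k*\psi_f$, and use the Cauchy--Schwarz inequality and Plancherel's theorem. Take $k(t)=\varepsilon^{1/2}e^{-i\omega t}k_0(\varepsilon t)$ with $k_0\in C_c^\infty$, and let $\varepsilon\to0$. Then $|\hat k|^2$ is a multiple of an approximate identity, and for almost every real $\omega$,
\[
\|G_0f\|_\dg^2\lesssim\|f\|_\cY^2+\|f\|_\cY\|G_0f\|_\cX .
\]
Lemma \ref{lem:local} gives $\|G_0f\|_\cX^2\lesssim\lambda^{1/2}(\|G_0f\|_\dg^2+\|f\|_\cY^2)$. Together these prove \eqref{eq:G0} almost everywhere on the real axis. An $H^2$ function with bounded boundary values obeys the same bound in the half-plane. Applying this after division by $(\omega+i+i|m|)^{1/2}$ proves \eqref{eq:G0}.

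For \eqref{eq:rad} we use the $r^p$ multiplier of \cite{DR}. Since $\psi_f$ has bounded energy and finite speed of propagation, $u=G_0f$ and $\partial u$ decay exponentially in $r$ in the $L^2$ sense. For large $r$, let $U$ be $(r^2+a^2)^{1/2}u$ in Boyer--Lindquist coordinates, and let a prime denote $\partial_{r_*}$. At bounded frequency,
\[
U''+\omega^2U+\eta\Delta_{S^2}U=H,\qquad \eta=\frac{\Delta}{(r^2+a^2)^2},\qquad |H|\lesssim r|f|+\Big(\frac{|\omega|}{r^2}+\frac1{r^3}\Big)|U| .
\]
Let $U_1=U'-i\omega U$. Let $\kappa\ge0$ be supported in this region and equal to $r$ for large $r$. Pairing with $\kappa U_1$ gives, with norms on $S^2$,
\begin{multline*}
\int\Big((\kappa'+2\kappa\Im\omega)\|U_1\|^2+\big(2\kappa\eta\Im\omega-(\kappa\eta)'\big)\|\nabla_{S^2}U\|^2\Big)dr_*\\
=-2\Re\int\kappa\langle H,U_1\rangle dr_* .
\end{multline*}
Both coefficients on the left are positive for large $r$, and $\kappa'\to1$. The contribution of bounded $r$ is controlled by $\|u\|_\cX^2$. Also $\int r^2\|H\|^2dr\lesssim\|f\|_\cY^2+\|u\|_\cX^2$. Hence $\int\|U_1\|^2dr\lesssim\|f\|_\cY^2$. Since $|r^{-2}l(pu)|\lesssim|U_1|+r^{-2}|U|$, this proves \eqref{eq:rad}.
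\end{proof}

We record two consequences of uniqueness for the wave equation; both are clear for compactly supported functions and follow in general by approximation. First, if a source $H$ is supported in $t\ge0$ and lies in $e^{Ct}L^2_t\cY$, then the retarded solution has transform $G_0\hat H$ for large $\Im\omega$. Second, if $\Im\omega>0$ and $u$ is a smooth function of frequency $(\omega,m)$ that decays exponentially with its derivatives, then $G_0\Box_gu=u$.

\section{Mode stability}\label{sec:mode}

\begin{lemma}\label{lem:mode}
Let $\Im\omega\ge0$. Suppose that $u$ has frequency $(\omega,m)$, that $Pu=0$ for $r>r_+$, and that
\begin{equation}\label{eq:outgoing}
\|u\|_\cX+\|r^{-3}lw\|<\infty .
\end{equation}
Then either $u=0$, or $\omega=m=0$ and $w$ is constant.
\end{lemma}

The proof occupies this section. We identify a function of frequency $(\omega,m)$ with its restriction to $v=0$. Then
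\[
l=\Delta\partial_r-2iK,\qquad e_\pm=\partial_\theta\pm\Big(a\omega\sin\theta-\frac m{\sin\theta}\Big).
\]
At fixed frequency the equation is elliptic in $r>r_+$, so $u$ is smooth there.

\subsection{Stationary, axisymmetric modes}
If $\omega=m=0$, then
\[
\partial_r(p^{-2}\Delta\partial_rw)+\operatorname{div}_{S^2}(p^{-2}\nabla_{S^2}w)=0 .
\]
By \eqref{eq:outgoing} and the Hardy inequality, $\partial_rw$ and $w/r$ lie in $L^2(dr\,d\sigma)$. Multiply by $\kappa\bar w$, where $\kappa(r)$ cuts off the regions $r-r_+\lesssim1/L$ and $r\gtrsim L$, and integrate. The terms containing $\kappa'$ are bounded by the integral of $|\partial_rw||w|/r$ over the support of $\kappa'$, which tends to zero as $L\to\infty$. Since $r_+>|a|$, we have $\Re p^{-2}>0$. Taking real parts shows that $w$ is constant. From now on, $(\omega,m)\ne(0,0)$.

\subsection{Regularity at the horizon}
By \eqref{eq:box}, the function $y=\partial_ru$ satisfies $\partial_r(\Delta y)-2iKy=\mathcal Bu$. Here $\mathcal B$ is a second order operator on $S^2$ that depends smoothly on $r\ge r_+$. Put $x=r-r_+$ and $\varsigma=2iK(r_+)/\Delta'(r_+)$, so that $\Re\varsigma\le0$. The homogeneous solutions behave like $x^{\varsigma-1}$ and are not square integrable, whereas $y$ is. Hence
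\[
y(x)=c_1(x)\int_0^1s^{-\varsigma}(c_2\mathcal Bu)(sx)\,ds
\]
with smooth functions $c_1$ and $c_2$. By \eqref{eq:outgoing}, $u$ is continuous up to $r_+$ with values in $L^2(S^2)$. By induction, $u\in C^k([r_+,\infty);H^{-2k}(S^2))$ for every $k$.

\subsection{Passing to the Teukolsky equation}
Define a one-form by
\[
A(l)=lw,\qquad A(n)=-nw,\qquad A(e_\pm)=\pm e_\pm w .
\]
Then $dA(l,e_+)=dA(n,e_-)=0$ and $dA(l,e_-)=-2le_-w$. From \eqref{eq:comm}, we find $A(\partial_v)=\nabla^\mu p\nabla_\mu w$ and
\begin{align*}
dA(n,l)+dA(e_-,e_+)&=(nl+\tl n+\te_-e_++\te_+e_-)w-4\bar p\,A(\partial_v)\\
&=2\rho^2\big(\Box_gw-2p^{-1}\nabla^\mu p\nabla_\mu w\big)=0 .
\end{align*}
Thus the complex conjugate of $dA$ is closed and self-dual, and it satisfies \eqref{eq:NP}.

For any solution of \eqref{eq:NP}, the first two equations give $l(p^2n\alpha)+e_+(p^2\te_-\alpha)=0$. Expanding this with the last identity in \eqref{eq:comm} gives
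\[
(ln+e_+\te_--2\bar p\,\partial_v)(p\alpha)=0 .
\]
We apply this to $\overline{dA}$ and conjugate. The result is that $\Psi=p^{-1}le_-w$ satisfies
\begin{equation}\label{eq:Teuk}
(ln+2i\omega r+\cS)\Psi=0,\qquad \cS=e_-\te_++2a\omega\cos\theta .
\end{equation}
Explicitly,
\[
-\cS=-\frac1{\sin\theta}\partial_\theta\sin\theta\,\partial_\theta+\frac{(m-\cos\theta)^2}{\sin^2\theta}+1+a^2\omega^2\sin^2\theta-2am\omega-2a\omega\cos\theta .
\]
This is the angular Teukolsky operator of spin $-1$, acting on smooth spin-weighted functions such as $\Psi(r,\cdot)$. It is a bounded perturbation of its value at $\omega=0$, which is self-adjoint with simple eigenvalues $j(j+1)$, $j\ge\max(1,|m|)$. The gaps between these tend to infinity, so the generalised eigenfunctions of $\cS^*$ are complete \cite[\S V.4.5]{Kato}.

Suppose that $\Psi\ne0$. Pair $\Psi$ with a Jordan chain of $\cS^*$ that does not annihilate it, and take the first member of the chain for which the pairing is non-zero. This gives an eigenvalue $\nu$ of $-\cS$ and a function $R\ne0$, smooth on $[r_+,\infty)$, with
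\begin{equation}\label{eq:radial}
\Delta R''-2iKR'+(2i\omega r-\nu)R=0 .
\end{equation}
Moving $e_-$ onto the eigenfunction shows that $|R|\lesssim r^{-1}\|lw\|_{L^2(S^2)}$. By \eqref{eq:outgoing},
\begin{equation}\label{eq:Rdecay}
r^{-1}e^{-i\omega r_*}R\in L^2(dr)\quad\text{near infinity}.
\end{equation}

Suppose first that $\omega\ne0$. Equation \eqref{eq:radial} has solutions asymptotic to $r$ and to $r^{-1}e^{2i\omega r_*}$, with expansions that can be differentiated. By \eqref{eq:Rdecay}, $R$ is a multiple of the second, and in particular $R''\ne0$. Differentiating \eqref{eq:radial} twice gives
\[
(\Delta R'')''-2i(KR'')'-(2i\omega r+\nu)R''=0 .
\]
Therefore $R_{-1}=\Delta e^{-i\int K/\Delta\,dr}R''$ solves the radial Teukolsky equation of spin $-1$,
\begin{equation}\label{eq:Tminus}
\Delta R_{-1}''+\Big(\frac{K^2+iK\Delta'}{\Delta}-4i\omega r-\nu\Big)R_{-1}=0 .
\end{equation}
The mode stability theorem \cite{Whiting,AMPW}, in the form of \cite[Theorem 1]{CT}, is as follows. Let $|a|<M$, $\Im\omega\ge0$ and $\omega\ne0$, and let $\nu$ be an eigenvalue of $-\cS$. If $R_{-1}$ solves \eqref{eq:Tminus}, $\Delta^{-1}e^{i\int K/\Delta\,dr}R_{-1}$ is smooth at $r_+$, and $r^{-1}e^{-i\omega r_*}R_{-1}$ has an asymptotic expansion in powers of $1/r$, then $R_{-1}=0$. Our $R_{-1}$ satisfies these conditions and is not zero, which is a contradiction.

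Suppose next that $\omega=0$, so that $\nu=j(j+1)$ with $j\ge1$. The Taylor coefficients of $R$ at $r_+$ satisfy
\[
(k+1)\big(k\Delta'(r_+)+2iam\big)R_{k+1}=\big(\nu-k(k-1)\big)R_k ,
\]
so they vanish for $k\ge j+2$. A solution that vanishes to infinite order at a regular singular point is zero, so $R$ is a polynomial. By \eqref{eq:Rdecay} it is constant, and then \eqref{eq:radial} gives $R=0$. This is again a contradiction. We conclude that $le_-w=0$.

\subsection{The kernel of the transformation}
Let $m\ne0$. The kernel of $e_\pm$ is spanned by the unbounded function $e^{\pm a\omega\cos\theta}\tan^{\pm m}(\theta/2)$. Hence $e_-(lw)=0$ implies $lw=0$. The first factorisation in \eqref{eq:factor} then gives $e_-(\sin\theta\,p^{-2}e_+w)=0$. It follows that $e_+w=0$, and so $w=0$.

Let $m=0$ and $\omega\ne0$. The kernel of $l$ is spanned by $e^{2i\omega r_*}$, which has no finite limit at $r_+$. By the regularity at the horizon, $l(e_-w)=0$ implies $e_-w=0$. The second factorisation in \eqref{eq:factor} then gives $l(\Delta p^{-2}nw)=0$, so $nw=0$ for the same reason. Thus $w=ce^{-i\omega(v-ia\cos\theta)}$. On $\Sigma_0$, we then have $|r^{-2}lw|\gtrsim|c|$ for large $r$, so \eqref{eq:outgoing} forces $c=0$. This proves Lemma \ref{lem:mode}.

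\section{The estimates for the Fackerell--Ipser equation}

\subsection{The resolvent with the complex potential}
For $\Im\omega>0$, the operator $VG_0$ is compact on the functions in $\cY$ with azimuthal number $m$. If $(1+VG_0)f=0$, then $G_0f$ satisfies the hypotheses of Lemma \ref{lem:mode}, by Lemma \ref{lem:G0}. Hence $G_0f=0$ and $f=0$. The Fredholm alternative shows that
\[
G(\omega)=G_0(\omega)\big(1+VG_0(\omega)\big)^{-1}
\]
is defined and holomorphic in the upper half-plane.

\begin{lemma}\label{lem:G}
For all $m$ and all $\Im\omega>0$, we have $[G(\omega)f]\lesssim\lambda^{1/2}\|f\|_\cY$.
\end{lemma}

\begin{proof}
By \eqref{eq:V} and \eqref{eq:G0}, the norm of $VG_0$ is $O(\lambda^{-1/2})$, which proves the estimate for large $\lambda$. If it fails for bounded $\lambda$, then there are a fixed $m$, frequencies $\omega_j\to\omega$ and functions $f_j\to0$ in $\cY$ such that
\[
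u_j=G(\omega_j)f_j=G_0(\omega_j)(f_j-Vu_j)\qquad\text{satisfies}\qquad[u_j]=1 .
\]
We pass to subsequences without comment.

Suppose that $(\omega,m)\ne(0,0)$. Then $u_j$ is bounded in $\cX$ and has a weak limit $u$, with $Vu_j\to Vu$ in $\cY$. The limit solves $Pu=0$, and it satisfies \eqref{eq:outgoing} by \eqref{eq:rad}. By Lemma \ref{lem:mode}, $u=0$. Then \eqref{eq:G0} gives $\|u_j\|_\cX\to0$, which is a contradiction.

Suppose that $\omega=m=0$. We subtract an approximate Coulomb solution. Let $\tau$ be $t$ plus a smooth function of $r$, with $\tau=t$ for $r\le r_++1$ and $\tau=v-2r_*$ for large $r$. Put $\Upsilon_\omega=p^{-1}e^{-i\omega\tau}$. For bounded $\omega$ with $\Im\omega\ge0$, we have $[\Upsilon_\omega]\lesssim|\omega|$ and $P\Upsilon_\omega=\omega k_\omega$, where
\[
k_\omega=-pe^{-i\omega\tau}\big(i\nabla^\mu(p^{-2}\nabla_\mu\tau)+\omega p^{-2}\nabla^\mu\tau\nabla_\mu\tau\big).
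\]
For large $r$, we have $l\tau=0$ and $e_\pm\tau=\pm ia\sin\theta$. Hence $|k_\omega|\lesssim r^{-3}$ on $\Sigma_0$, and $k_\omega\to k_0$ in $\cY$ as $\omega\to0$.

Put $c_j=\ell(pu_j)$, $b_j=\omega_jc_j$ and $\tilde u_j=u_j-c_j\Upsilon_{\omega_j}$. The time derivative in $[u_j]$ shows that $|b_j|\lesssim1$. Thus $[\tilde u_j]\lesssim1$. Since $\ell(p\tilde u_j)=0$, the inequality \eqref{eq:Hardy} shows that $\tilde u_j$ is bounded in $\cX$. The function $\Upsilon_{\omega_j}$ decays exponentially, so
\begin{equation}\label{eq:tilde}
\tilde u_j=G_0(\omega_j)\big(f_j-b_jk_{\omega_j}-V\tilde u_j\big).
\end{equation}
The limits $b$ and $\tilde u$ satisfy $P\tilde u=-bk_0$ and $\ell(p\tilde u)=0$. By \eqref{eq:rad}, $\tilde u$ satisfies \eqref{eq:outgoing}, so $\partial_r(p\tilde u)\in L^2(dr\,d\sigma)$.

The function $w_1=p\tilde u-ib\tau$ solves $\nabla^\mu(p^{-2}\nabla_\mu w_1)=0$ and has stationary gradient. Therefore its flux
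\[
\int_{S^2}p^{-2}(l+\Delta n)w_1\,d\sigma
\]
is independent of $r$. The contribution of $p\tilde u$ is $2\int p^{-2}\Delta\partial_r(p\tilde u)\,d\sigma$, which tends to zero along sequences $r\to r_+$ and $r\to\infty$. By \eqref{eq:mean}, the contribution of $-ib\tau$ is $-8\pi ib$ at the horizon and $8\pi ib$ for large $r$. Hence $b=0$.

Lemma \ref{lem:mode} now shows that $p\tilde u$ is constant, and $\ell(p\tilde u)=0$ gives $\tilde u=0$. By \eqref{eq:tilde}, $\|\tilde u_j\|_\cX\to0$. Thus $[u_j]\lesssim[\tilde u_j]+|b_j|\to0$, which is a contradiction.
\end{proof}

\subsection{Closing the energy estimate}\label{sec:close}
Let $u$ be as in Theorem \ref{thm:FI}. Subtracting a multiple of $1/p$ does not change $Du$. By \eqref{eq:Hardy}, we may therefore assume that $E[u](0)\lesssim\cE[u](0)$.

We compare $u$ with the solution obtained by switching off the potential. Let $\psi$ have the same data as $u$ and solve $(\Box_g+(1-\chi)V)\psi=0$. Then
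\begin{equation}\label{eq:split}
u=\psi+z,\qquad Pz=f:=-\chi V\psi,\qquad z=0\text{ for }t\le2 .
\end{equation}
For $t\ge3$, the function $\psi$ solves the wave equation. The energy estimate on a bounded time interval and \eqref{eq:DRS} give
\begin{equation}\label{eq:psi}
\sup_{t\ge0}E[\psi](t)+\int_0^\infty\|\psi\|_\dg^2dt\lesssim\cE[u](0).
\end{equation}
Let $N$ denote any function of real $(\omega,m)$ with $\sum_m\int N^2d\omega\lesssim\cE[u](0)$. The function $\Box_g(\chi\psi)$ is supported in $2\le t\le3$, and its $L^2$ norm over $r\in I_1$ is bounded by $C\cE[u](0)^{1/2}$. Lemma \ref{lem:local} therefore gives
\begin{equation}\label{eq:psiref}
\lambda^{-1/4}\|1_{I_0}\partial\widehat{\chi\psi}\|\lesssim N .
\end{equation}
Outside $I_0$, the estimate \eqref{eq:psi} controls $r^{-2}\chi\psi$ and its $t$ and $\varphi$ derivatives in $L^2(\cM)$. Combining the two regions,
\begin{equation}\label{eq:f}
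\|\hat f\|_\cY\lesssim\|r^{-2}\widehat{\chi\psi}\|\lesssim\lambda^{-3/4}N .
\end{equation}

The energy of $z$ grows at most exponentially. For large $\Im\omega$, we thus have $\hat z=G_0(\hat f-V\hat z)$, that is, $\hat z=G\hat f$. The right-hand side is holomorphic for $\Im\omega>0$. Since $f$ vanishes for $t\le0$, the bound \eqref{eq:f} shows that $(\omega+i+i|m|)^{1/2}\hat f$ belongs to $H^2$. Lemma \ref{lem:G} and the Paley--Wiener theorem now show that $[z]\in L^2_t$, and that
\begin{equation}\label{eq:z}
[\hat z]\lesssim\lambda^{1/2}\|\hat f\|_\cY\qquad\text{for almost every real }\omega .
\end{equation}
From \eqref{eq:f} and \eqref{eq:z}, we get
\[
\int_0^\infty\big([z]^2+\|f\|_\cY^2\big)dt\lesssim\cE[u](0).
\]
This estimate does not degenerate at the trapped set, so \eqref{eq:FIprelim} gives $\cE[z](t)\lesssim\cE[u](0)$. Adding \eqref{eq:psi} proves \eqref{eq:FIEnergy} and \eqref{eq:FIMor}, and adding \eqref{eq:psiref} proves \eqref{eq:FIRef}. This completes the proof of Theorem \ref{thm:FI}.

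\section{Pseudodifferential refinements for the Maxwell field}

Let $F$ be as in Theorem \ref{thm:Maxwell}. Averaging \eqref{eq:Gauss} over a shell gives $|q|^2\lesssim E_{\mathrm{em}}(0)$. After subtracting $F_q$, we may assume that $\cF$ has compactly supported data, and hence zero charge. Write $E_0=\|\cF(0)\|^2$. In this section, $N$ denotes any function with $\sum_m\int N^2d\omega\lesssim E_0$.

The function $u=p\phi$ solves \eqref{eq:FI}. Theorem \ref{thm:FI} bounds $\|\partial_tu\|$, so $\|u(t)\|$ grows at most linearly. By Lemma \ref{lem:transport}, with $I$ a single point, $\|\cF(t)\|$ grows at most polynomially. All Fourier transforms below therefore exist as tempered distributions. We decompose $u=\psi+z$ as in \eqref{eq:split}, and \eqref{eq:z} remains valid. The other bounds of Section \ref{sec:close} must be replaced, since $\cE[u](0)$ contains one more derivative than $E_0$. Our aim is to prove
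\begin{equation}\label{eq:goal}
\|\zeta^{1/2}r^{-(1+\delta)/2}\widehat{\chi\phi}\|\lesssim N .
\end{equation}

\subsection{The wave equation for a smoothed solution}
At fixed $r$, the Carter operator $\Lambda$ is self-adjoint on $L^2(\R_t\times S^2)$, and $\|e_+f\|^2+\|e_-f\|^2=2\langle\Lambda f,f\rangle$ in this space. Since $|Zt|\le|a|$, the usual local energy inequality shows that $\cos(s\sqrt\Lambda)$ enlarges supports in $t$ by at most $|as|$.

Let $k\ge0$ be a non-zero even Schwartz function whose Fourier transform is supported in $|s|\le1/(1+|a|)$. Let $\eta$ be the convolution of $k$ with $(1+x^2)^{-1/2}$, so that $\eta(x)\approx(1+x^2)^{-1/2}$. Define $B=\eta(\sqrt\Lambda)$. Writing $B$ as an integral of the operators $\cos(s\sqrt\Lambda)$, as in \cite{CGT}, we see that it has the following properties.
\begin{enumerate}
\item It commutes with $n$, $l$, $\rho^2\Box_g$ and functions of $r$.
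\item It enlarges supports in $t$ by at most $1$.
\item The operators $B$ and $e_\pm B$, and by duality $B\te_\pm$, are bounded on $L^2(\R\times S^2)$.
\item At each real frequency, $\|f\|\lesssim\|Bf\|+\|e_+Bf\|+\|e_-Bf\|$ in $L^2(S^2)$.
\end{enumerate}

Consider the slab $0\le t\le7$. There the local energy estimate gives $\|\cF(t)\|^2\lesssim E_0$. We have $(\Box_g+(1-\chi)V)z=-\chi Vu$ and $|Vu|\lesssim|\phi|$, so also $E[z](t)\lesssim E_0$. In particular, $\|r^{-1}\psi\|^2\lesssim E_0$ on the slab.

Call a function \emph{admissible} if it has the form $\te_+f_++\te_-f_-+f_0$, where the squared $L^2$ norms of $f_\pm$ and $f_0$ on the slab are bounded by $CE_0$. By \eqref{eq:NP},
\[
nu=p\,\te_+\beta-\phi,\qquad lu=p\,\te_-\alpha-\Delta\phi .
\]
Since $e_\pm p=ia\sin\theta$, it follows that $n\psi$ and $r^{-2}l\psi$ are admissible. On $r\in I_1$, the function $Z\psi$ is also admissible, as are the products of all three with smooth functions of $(t,r)$ and with $Z\chi=a\sin\theta\,\chi'$. Now
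\[
\rho^2\Box_g(\chi\psi)=(n\chi)l\psi+(l\chi)n\psi+2(Z\chi)Z\psi+\rho^2\big(\Box_g\chi-\chi(1-\chi)V\big)\psi .
\]
Thus $n(\chi\psi)$, $l(\chi\psi)$ and $\rho^2\Box_g(\chi\psi)$ are admissible on $r\in I_1$.

Put $\tilde\psi=B(\chi\psi)$. This function vanishes for $t\le1$ and solves the wave equation for $t\ge4$. Properties (1)--(3) give
\begin{gather*}
\int_{t\le5}r^{-2}\big(|\tilde\psi|^2+|e_\pm\tilde\psi|^2\big)+\int_{t\le5,\ r\in I_1}\big(|\partial\tilde\psi|^2+|\Box_g\tilde\psi|^2\big)\lesssim E_0,\\
\int_4^5E[\tilde\psi]\,dt\lesssim E_0 .
\end{gather*}
By the second bound, we may apply \eqref{eq:DRS} from some time in $[4,5]$ at which $E[\tilde\psi]\lesssim E_0$. With the first bound, this controls $r^{-(3+\delta)/2}\tilde\psi$ in $L^2(\cM)$, and $r^{-(3+\delta)/2}e_\pm\tilde\psi$ in $L^2$ outside $I_0$. It also bounds the right-hand side of Lemma \ref{lem:local}, for the transform of $\tilde\psi$, by $N^2$. That lemma and property (4) give
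\begin{equation}\label{eq:psiL2}
\|\zeta^{1/2}r^{-(3+\delta)/2}\widehat{\chi\psi}\|\lesssim N .
\end{equation}

\subsection{Controlling the terms arising from the potential}
By \eqref{eq:psiL2}, $\|\hat f\|_\cY\lesssim\lambda^{1/4}N$. Hence \eqref{eq:z} gives
\begin{equation}\label{eq:zMax}
[\hat z]\lesssim\lambda^{3/4}N .
\end{equation}
Unless $m=0$ and $|\omega|\le1$, the estimate \eqref{eq:V} and the remark after it yield
\begin{equation}\label{eq:zL2}
\|r^{-(3+\delta)/2}\hat z\|\lesssim\lambda^{-1}[\hat z]\lesssim N .
\end{equation}

At the remaining frequencies, we use the vanishing of the charge. Let $\Theta_*$ be the projection to $m=0$, followed by a smooth, compactly supported multiplier in $\omega$ that equals $1$ on $[-1,1]$. Let $\alpha_*$, $w_*$ and $\beta_*$ be the transformed components of $\Theta_*(\chi\cF)$. They satisfy \eqref{eq:Gauss} with $q=0$. They also satisfy \eqref{eq:NP}, up to errors that come from $d\chi\wedge\cF$ and are $O(N)$ in $L^2$ on the shell $r\le r_++1$. The functions
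\[
\eta_\pm=\pm\omega^{-1}\big(1-e^{\pm a\omega\cos\theta}\big)
\]
are smooth in $(\omega,\theta)$ and satisfy $e_\pm\eta_\pm=a\sin\theta$. Substitute this for $a\sin\theta$ in \eqref{eq:Gauss}, integrate by parts, and use \eqref{eq:NP}. Up to errors of the same kind, the result is
\[
\int_{S^2}(r^2+a^2)p^{-2}w_*\,d\sigma=\frac i2\int_{S^2}p^{-2}\big(\eta_+lw_*+\Delta\eta_-nw_*\big)d\sigma .
\]
Integrate this against a smooth function of $r$ that has integral $1/4\pi$ and is supported inside the shell. By \eqref{eq:mean}, the left-hand side becomes $\ell(w_*)$, for a functional $\ell$ to which \eqref{eq:Hardy} applies.

Now insert
\begin{equation}\label{eq:three}
\chi u=\chi\psi-(1-\chi)z+z .
\end{equation}
At these frequencies $\zeta\gtrsim1$. After an integration by parts in $r$, the first term contributes $O(N)$ to both sides, by \eqref{eq:psiL2}. So does the second term, which is supported in the slab. The third term contributes $O(N)$ to the right-hand side, by \eqref{eq:zMax}. Therefore $|\ell(p\,\widehat{\Theta_*z})|\lesssim N$. Then \eqref{eq:Hardy} gives $\|r^{-(3+\delta)/2}\widehat{\Theta_*z}\|\lesssim N$.

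Combining this with \eqref{eq:psiL2}, \eqref{eq:zL2} and \eqref{eq:three}, and recalling that $|\phi|\approx|u|/r$, we obtain \eqref{eq:goal}.

\subsection{Closing the energy estimate}
Let $\Theta(\omega,m)$ be a multiplier with $|\partial_\omega^k\Theta|\le C_k(1+|\omega|)^{-k}$ uniformly in $m$. Let $I$ be an interval as in Lemma \ref{lem:transport}, and suppose that
\begin{equation}\label{eq:Theta}
|\Theta|^2\lesssim\zeta\qquad\text{for }r\notin I .
\end{equation}
The form $\Theta(\chi\cF)$ is self-dual, and its exterior derivative is $\Theta J$, where $J=d\chi\wedge\cF$. Since $J$ is supported in $2\le t\le3$ and $\Theta$ and $\partial_\omega\Theta$ are bounded,
\[
\Big(\int\|\Theta J\|\,dt\Big)^2\lesssim\int(1+t^2)\|\Theta J\|^2dt\lesssim E_0 .
\]
Lemma \ref{lem:transport} with $t_0\to-\infty$, together with \eqref{eq:goal} and \eqref{eq:Theta}, gives
\begin{equation}\label{eq:piece}
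\sup_t\|\Theta(\chi\cF)\|^2+\int_{r\notin I}\frac{|\Theta(\chi\cF)|^2}{r^{1+\delta}}\lesssim E_0 .
\end{equation}
To justify this use of the lemma, first cut $\chi\cF$ off smoothly at a large time $T$. Applying $\Theta$ then gives a smooth form, with bounded support in $r$, that decays rapidly in $t$. Apply the lemma to it on $(-\infty,t_1]$ and let $T\to\infty$. The errors tend to zero, because the kernel of $\Theta$ decays rapidly in time away from the diagonal while $\|\cF\|$ grows only polynomially.

Choose a finite smooth partition of unity $1=\sum_j\Theta_j(\omega,am)$. Let $\Theta_0$ have compact support, and let the other $\Theta_j$ vanish near the origin and be homogeneous of degree $0$ for large arguments. Recall that $r_0\in I_1$ is a continuous function of the direction of $(\omega,am)$. We can therefore arrange that, on the support of $\Theta_j$ with $j\ge1$, the point $r_0$ stays in the middle third of an interval $I^j\subset I_*$ of length at most $\epsilon$. Then \eqref{eq:Theta} holds for $\Theta_j$ and $I^j$. For $\Theta_0$, it holds with $I$ a single point, since $\mu$ is bounded on its support.

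Summing \eqref{eq:piece} over $j$, and using the local energy estimate for $t\le3$, proves \eqref{eq:MaxEnergy} and \eqref{eq:MaxMor}. Finally, \eqref{eq:Theta} holds for $\Theta=\Gamma$ with $I$ a single point, which gives \eqref{eq:MaxRef}. This completes the proof of Theorem \ref{thm:Maxwell}.

\begin{remark}\label{rem:exact}
For any entire function $\Phi$, the function $w=\Phi(v-ia\cos\theta)$ satisfies $nw=e_-w=0$. By \eqref{eq:factor}, $u=w/p$ solves \eqref{eq:FI}. Take $\Phi(x)=e^{-i\omega x}$ with $\omega\ne0$. Integrating against $e^{a\omega\cos\theta}$ and using \eqref{eq:mean} shows that $\te_-\alpha=p^{-2}lw$ has no bounded solution $\alpha$ of the same frequency. Thus this $u$ does not come from a Maxwell mode.

These solutions also show that $\cE$ cannot be replaced by the standard energy $E$ in \eqref{eq:FIEnergy}. If $\Phi'(x)=e^{-(x-L^2)^2/L^2}$ and $\Phi(-\infty)=0$, then $E[u](0)\approx L$ for large $L$. As $t\to\infty$, however, $w\to\sqrt\pi L$ locally, so $E[u](t)\gtrsim L^2$ at late times.
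\end{remark}

\begin{remark}
The constants are not claimed to be uniform as $|a|\to M$, and the linearised Einstein system is not treated here. Theorem \ref{thm:FI} has no unconditional analogue for the member $s=2$ of the family in \cite{AA}. Already for $a=0$, its spherically symmetric solutions reduce to a one-dimensional wave equation with the negative potential $-6M(1-2M/r)r^{-3}$. This potential has a bound state, which gives an exponentially growing solution.
\end{remark}

\end{document}
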